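\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Free Burnside groups of even exponent]{Free Burnside groups of even exponent: from 8000 to 2000}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that $B(m,n)$ is infinite when $m\geq2$ and $n\geq2000$ is a multiple of $16$. The previous bound, due to Lysenok, was $8000$. Consequently the hypothesis that $n$ is odd can be dropped from the theorem of Judin and Rocca for $n\geq3913$, and from the recent bound $377$ for $n\geq3001$. Each relator is replaced by a finite graph containing the earlier relators that overlap it substantially. Short polygons formed by these graphs are trees. Their nerve is therefore systolic, which reduces the study of finite subgroups to computations in dihedral groups.
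\end{abstract}
\maketitle

Write $B(m,n)$ for the quotient of the free group $F_m$, $m\geq2$, by all $n$th powers. For odd $n$, Judin and Rocca~\cite{jr} showed that it is infinite when $n\geq491$, lowering the bound $557$ of Atkarskaya, Rips, and Tent~\cite{art}. A recent series of outlines~\cite{mms,mm} reaches $377$, and Adian~\cite{adian} sketched an argument for $101$. Without the parity hypothesis much less is known. After the work of Ivanov~\cite{ivanov}, Lysenok~\cite{lysenok} proved infinitude for multiples of $16$ from $8000$ on, and hence for all $n\geq8000$. Let $D$ be the dihedral group of order $2n$.

\begin{theorem}
Let $m\geq2$ and let $n\geq2000$ be divisible by $16$. Then $B(m,n)$ is infinite, and each of its finite subgroups embeds in a direct power of $D$.
\end{theorem}

In particular $B(2,2048)$ and $B(2,4096)$ are infinite. If $16\nmid n$, then $B(m,n)$ maps onto $B(m,q)$ for an odd $q\geq n/8$. This gives the following.

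\begin{corollary}
Let $m\geq2$. The group $B(m,n)$ is infinite for every integer $n\geq3913$, by the Theorem and~\cite{jr}. With the odd bound $377$ in place of $491$, it is infinite for every $n\geq3001$.
\end{corollary}

Using only~\cite{art} gives $n\geq4441$. We do not lower the bound for odd exponents, and we do not reach a bound independent of parity that is comparable to it. Divisibility by $16$, rather than by $4$, is needed at one point, in Lemma~\ref{lem:chain}. Replacing $16$ by $8$ there would give all $n\geq2000$; we have not been able to do so.

The idea of thickening a relator by the earlier relators that it overlaps is McCammond's~\cite{gsct}. In~\cite{mccammond} he announced infinitude for all $n\geq1260$, describing the announcement as preliminary and the number as provisional. To our knowledge that proof has not appeared. We choose periods as Ol'shanskii does~\cite{olsh}, and reduce diagrams as in graphical small cancellation~\cite{gruber}. That the nerve of a small cancellation complex is systolic goes back to Wise; see~\cite{op}. The role of dihedral products, half-turns and quarter-turns comes from~\cite{ivanov,lysenok,coulon}. Beyond standard facts on van Kampen diagrams and virtually cyclic groups, the proof of the Theorem uses one outside result, a fixed point theorem of Chepoi and Osajda~\cite{co}.

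Fix $m$ and $n$ as in the Theorem, and put
\[
 t=0.155n,\qquad s=n/2+34,\qquad c=37,\qquad K=0.015n\geq30,\qquad K_0=0.07n\geq140.
\]
Let $\gamma(x)=1+28x$ for $x<1/28$ and $\gamma(x)=2+35x$ otherwise. We have $t+c\leq2t\leq s$ and
\begin{gather}
 s+3t<n,\qquad 2(n-s-2t-2c)>t+c,\qquad 5(t+c)<n,\label{eq:euler}\\
 2(1.25K+59)\leq t-91,\qquad 1.25K_0+33\leq t-91.\label{eq:room}
\end{gather}

Put $G_0=F_m$. Let $A_i$ be a shortest word of infinite order in $G_{i-1}$, let $L_i$ be its length, and put $G_i=G_{i-1}/\ncl{A_i^n}$. If there is no such word, the sequence stops. Clearly $L_1\leq L_2\leq\cdots$. Let $\Gamma_i$ be the Cayley graph of $G_i$, and $\ell_i$ the line in $\Gamma_{i-1}$ through $1$ labelled by the powers of $A_i$. All graphs are labelled by the generators, and distinct edges with the same label have distinct initial and distinct terminal vertices. Maps preserve labels.

At stage $r$ we have, for each $i\leq r$, a connected graph $X_i$ with $\ell_i\subseteq X_i\subseteq\Gamma_{i-1}$, its stabilizer $E_i\leq G_{i-1}$, and a real function $\theta_i$ on its vertices. Put $R_i=X_i/\gen{A_i^n}$. The \emph{winding} $w(p)$ of a path in $R_i$ is the absolute value of the change of $\theta_i$ along a lift. A \emph{core path} is a subpath of a line $g\ell_i$ with $g\in E_i$, or the image of one; its length is counted in periods of $L_i$ edges.

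A connected graph $C$ is \emph{$u$-closed} at stage $r$ if the following holds: whenever a path $p$ in $R_i$, $i\leq r$, has $w(p)>u$ and has the label of a path $p'$ in $C$, some map $R_i\to C$ carries $p$ to $p'$. We say \emph{closed} for $u=t$ and \emph{semiclosed} for $u=s$. The induction hypotheses are as follows.

\smallskip
\noindent\textbf{IH 1.} The graph $X_i/\gen{A_i}$ is finite. The group $E_i$ embeds in some $D_\infty\times D^k$, and the first coordinate of $A_i$ generates the translations of $D_\infty$. Elements of $E_i$ change $\theta_i$ to $\pm\theta_i+\mathrm{const}$, and $A_i$ changes it to $\theta_i+1$.

Thus $\gen{A_i^n}$ is normal in $E_i$. The group $S_i=E_i/\gen{A_i^n}$ embeds in $D\times D^k$ and acts freely on $R_i$.

\smallskip
\noindent\textbf{IH 2.} Let $p$ in $R_i$ and $p'$ in $R_j$ have the same label, with $i\leq j$. If $i=j$, either an element of $S_i$ carries $p$ to $p'$, or $w(p),w(p')\leq12$. If $i<j$, then $w(p')\leq c$, and either a map $R_i\to R_j$ carries $p$ to $p'$, or $w(p)\leq t$. If $i<j$ and $L_j\leq KL_i$, then $w(p)\leq1.25K+59$.

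\smallskip
\noindent\textbf{IH 3.} In IH 2, exclude the case where $i=j$ and an element of $S_i$ carries $p$ to $p'$. Then the common label has length at most $45L_j$ as an element of $G_{j-1}$, and at most $28L_j$ if $i=j$. If $p'$ is a core path, it has at most $\gamma(L_i/L_j)$ periods.

\smallskip
\noindent\textbf{IH 4.} The diameter of $R_i$ is at most $0.51nL_i$. A path of length $d$ in $R_i$ has winding at most $1.25d/L_i+21$, and a geodesic of $R_i$ has winding at most $n/2+22$. Core paths of one period are geodesics of $R_i$.

\smallskip
\noindent\textbf{IH 5.} At stage $i-1$, the graph $X_i$ is closed and $\ell_i$ is semiclosed. If $Q\subseteq X_i$ is closed at that stage and contains no core path of more than $\omega$ periods, then $\theta_i(Q)$ has diameter at most $\max(\omega,4)$.

\smallskip
Sections 1 and 2 draw consequences at stage $r$, and Section 3 constructs stage $r+1$. Each heading carries the constant that governs its step.

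\section{Closed graphs and their neighbourhoods}

\noindent\textbf{5. Polygons with closed sides.} By IH 2 every $R_i$ is closed. By IH 4 vertices and edges are closed, and geodesics of $\Gamma_r$ are semiclosed.

A loop in $R_i$ has winding in $n\mathbb Z$. If the winding is zero, its label is trivial in $G_{i-1}$. Hence every word trivial in $G_r$ bounds a diagram whose faces are labelled by loops of nonzero winding in $R_1,\ldots,R_r$. We order diagrams lexicographically by their numbers of faces of ranks $r,\ldots,1$, and then by their number of edges. A \emph{polygon} with sides $C_1,\ldots,C_k$ is a loop $p_1\cdots p_k$ in $\Gamma_r$, where $p_i$ is a path in a graph $C_i$ mapped to $\Gamma_r$. Its \emph{minimal diagram} is the least one over all choices of the $p_i$ with given endpoints.

\begin{lemma}\label{lem:polygon}
\textup{(a)} A map from a semiclosed graph to $\Gamma_r$ is injective.

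\textup{(b)} Consider a polygon with at most five closed sides, or with at most four semiclosed sides of which all but one are closed. Its minimal diagram is a tree in which the $p_i$ are simple.

\textup{(c)} Let $C,C'$ be disjoint closed subgraphs. Let $q,q'$ be semiclosed paths from $C$ to $C'$ which meet $C\cup C'$ only at their ends. In the minimal diagram of this quadrilateral, each face has one arc on $q$, one arc on $q'$, and at most two other arcs, called rungs. A rung is shared with the adjacent face or with $C$ or $C'$. An edge of $q$ lying on no face lies on $q'$.
\end{lemma}
\begin{proof}
Take a minimal diagram of a polygon with semiclosed sides. Assume for the moment that a path in a semiclosed graph is a loop whenever its label bounds a smaller diagram. Then face boundaries and the $p_i$ are simple in the diagram, since otherwise an enclosed subdiagram could be deleted. Here and below, a face whose winding becomes zero is replaced by faces of lower rank.

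Suppose that faces of ranks $i\leq j$ share an arc. If a map $R_i\to R_j$ matched its two lifts, the faces could be merged into one face of rank $j$. So by IH 2 the arc has winding at most $t$ in the first face and at most $c$ in the second. An arc shared with a $u$-closed side has winding at most $u$, since otherwise the side could be pushed across the face.

Let $\Delta$ be a maximal subdisc, with $f\geq1$ faces. The $p_i$ being simple, its boundary consists of at most $k$ paths, each in one side. Erase the vertices of degree two other than the ends of these paths. Euler's formula leaves at most $3f+k-3$ arcs. The windings around each face add up to at least $n$. If all sides are closed, we get $fn\leq(3f+k-3)(t+c)$, which by \eqref{eq:euler} is impossible for $k\leq5$. If each face has at most one arc on the sides that are not closed, we get
\begin{equation}\label{eq:count}
 fn\leq fs+(2f+k-3)(t+c).
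\end{equation}
For $k\leq4$ this contradicts \eqref{eq:euler} when $f\geq2$, and when $f=1$ we have instead $n\leq s+3t$, again a contradiction.

No face has two arcs on one side. Otherwise choose such a face and two such arcs enclosing as few faces as possible. The boundary of the face acts as a closed side for the enclosed subdiagram, and the case $k=2$ of the preceding count applies to it.

A least counterexample to (a) is a polygon with $k=1$ satisfying our assumption. Its diagram has no faces, so its label is freely trivial and the path is a loop after all. This proves (a), removes the assumption, and proves (b).

For (c), cut the diagram along the faces which have arcs on both $q$ and $q'$. Each remaining piece has at most four sides, and each of its faces has at most one arc on $q\cup q'$. So the pieces contain no faces.
\end{proof}

The translates of the images of $R_i$ in $\Gamma_r$ are the \emph{cells} of rank $i$. Such a cell $W$ has \emph{scale} $|W|=L_i$, and by IH 2 its stabilizer is conjugate to $S_i$. We shall use the following consequences of Lemma~\ref{lem:polygon}(b) freely.
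\begin{enumerate}
\item[(i)] A semiclosed path with ends in a closed graph lies in that graph. In particular closed graphs are convex, so any nonempty intersection of closed graphs is closed. The intersection of a closed and a semiclosed graph is connected or empty.
\item[(ii)] Two closed graphs and a semiclosed graph which meet pairwise have a common vertex.
\item[(iii)] In a quadrilateral as in (b), two opposite sides meet. A side which is itself a path is covered by the other sides.
\end{enumerate}

\medskip
\noindent\textbf{91. Bushes.} A cell $W$ carries a function $\theta_W$ with values in $\mathbb R/n\mathbb Z$. The \emph{spread} of a graph $C$ on $W$ is the diameter of $\theta_W(W\cap C)$. An edge has winding less than $23$. Therefore, if the spread is at most $u\leq2t$, every path in $W\cap C$ has winding at most $u$.

If $Q$ is closed and contains no core path of $W$ of more than $\omega$ periods, its spread on $W$ is at most $\max(\omega,4)$. Indeed $W\cap Q$ is connected, and a component of its preimage in $X_i$ is closed at stage $i-1$, so IH 5 applies. Core paths of at most $n/2$ periods are semiclosed, by IH 2, 4 and 5. Those of one period are geodesic in $\Gamma_r$, by IH 4 and convexity.

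For a subgraph $C$ and $\rho>0$, put $\rho_j=\rho K^{1-j}$ and $C_0=C$. Let $C_j$ be the union of $C_{j-1}$ with all cells of scale at most $\rho_j$ that meet it, and put $Y(C,\rho)=\bigcup_jC_j$. A \emph{$\rho$-bush} is a graph $Y(U,\rho/K)$, where $U$, its \emph{root}, is a cell of scale at most $\rho$. Its diameter is at most $0.51n\rho(K+1)/(K-1)\leq0.55n\rho$. For each $j$, the graph $Y(C,\rho)$ is the union of $C_j$ and the $\rho_{j+1}$-bushes whose roots meet $C_j$.

\begin{lemma}\label{lem:bush}
\textup{(a)} Bushes are closed. A core path of $W$ inside a $\rho$-bush has at most $45.5$ periods if $\rho<|W|$, at most $13$ if $\rho\leq K|W|/K_0$, and at most $1.75$ if $\rho\leq|W|/K_0$.

\textup{(b)} Let $C$ be semiclosed, with spread at most $t-91$ on every cell $W\not\subseteq C$ of scale greater than $\rho$. Then $Y(C,\rho)$ is closed.
\end{lemma}
\begin{proof}
We use induction on $\rho$, dividing by $K$ at each step; for $\rho<1$ there is nothing to prove. The root of a $\rho$-bush satisfies the hypothesis of (b) for $\rho/K$, by IH 2 and \eqref{eq:room}. So $\rho$-bushes are closed.

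Let $f(x)$ be the largest number of periods of a core path of $W$ in a $\rho'$-bush, where $\rho'\leq\rho$, $\rho'\leq x|W|$ and $\rho'<|W|$. It suffices to bound paths of at most $n/2$ periods. Each end of such a path lies in the root or in a $(\rho'/K)$-bush meeting the root. By (iii), the root and two such bushes cover the path, and by (i) each meets it in a subpath. Thus IH 3 gives
\[
 f(x)\leq\gamma(x)+2f(x/K).
\]
Moreover $f(x)\leq0.55nx$ when the right side is less than one. Starting from $f(1/(KK_0))\leq0.262$ we obtain $f(1/K_0)\leq1.75$ and $f(K/K_0)\leq13$. Starting from $f(K^{-3})\leq0.041$ we obtain $f(K^{-2})\leq1.12$, $f(1/K)\leq4.2$ and $f(1)\leq45.5$. This proves (a).

For (b), call the least $j\geq0$ with $\rho_{j+1}<|W|$ the \emph{level} of $W$. We show by induction on $j$ that $C_j$ is semiclosed, and that $Y=Y(C,\rho)$ has spread at most $t$ on every cell $W\not\subseteq C_j$ of level $j$.

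Let $j\geq1$, and let $W\not\subseteq C_j$ have level at least $j$. Then $W$ misses $C_{j-1}$. Two vertices of $W\cap C_j$ lie in cells $U,U'$ added at step $j$. In the quadrilateral $W,U,C_{j-1},U'$, the cells $U,U'$ must meet, and by (ii) they meet in $W$. So $C_j$ has spread at most $2t$ on $W$. Cells of lower level are covered by the induction, so $C_j$ is semiclosed. If $W$ has level exactly $j$, then $|U|,|U'|<K|W|$. By IH 2 and \eqref{eq:room}, the spread of $C_j$ on $W$ is then at most $t-91$. For $j=0$ this bound is the hypothesis.

Now take two vertices of $W\cap Y$, with $W$ of level $j$. They lie in graphs $Q,Q'$, each a vertex of $C_j$ or a $\rho_{j+1}$-bush meeting $C_j$. In the quadrilateral $W,Q,C_j,Q'$, either $Q$ meets $Q'$ or $W$ meets $C_j$. By (ii), either $Q$ and $Q'$ meet in $W$, or both meet $W\cap C_j$. Hence
\begin{equation}\label{eq:spread}
 \text{spread of }Y\ \leq\ \text{spread of }C_j\ +\ 2\,(\text{largest spread of a }\rho_{j+1}\text{-bush}),
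\end{equation}
all taken on $W$. By (a) this is at most $t$.
\end{proof}

\section{Finite subgroups}

\noindent\textbf{4. Lifts.} Let $r\geq1$. A \emph{lift} of a finite group $H\leq G_r$ is a subgroup of $G_{r-1}$ mapping isomorphically onto $H$. For a cell $V$ of rank $r$, let $\pi_V\colon\Stab(V)\to D$ be the first coordinate in IH 1. We say that $H$ \emph{rotates} $V$ if it stabilizes $V$ and $\pi_V(H)$ contains a nontrivial rotation. A subgroup of $D$ without such a rotation is trivial or generated by one reflection.

When working in $\Stab(V)$, we write $A$ for the corresponding conjugate of $A_r$. Since $4\mid n$, all $(n/2)$th powers in $D$ are central. So $\sigma=A^{n/2}$ is a central involution of $\Stab(V)$, and $\pi_V(\sigma)$ is the half-turn.

We use the following case of~\cite[Theorems A and E]{co}. \emph{Let a group act properly on a locally finite, finite-dimensional, simply connected flag complex without induced cycles of length $4$ or $5$. Then the fixed set of each finite subgroup is nonempty and contractible.}

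\begin{lemma}\label{lem:lift}
Let $H\leq G_r$ be finite.

\textup{(a)} The group $H$ is trivial or stabilizes a cell. Hence it embeds in a power of $D$. The map $G_{r-1}\to G_r$ is injective on finite subgroups.

\textup{(b)} Either $H$ has a lift or it rotates a cell of rank $r$, but not both. In the second case it stabilizes no other cell.

\textup{(c)} Any two lifts of $H$ are conjugate by an element whose image centralizes $H$.
\end{lemma}
\begin{proof}
We may assume $H\neq1$ and, by induction, that nontrivial finite subgroups of $G_{r-1}$ stabilize cells. Form the flag complex whose vertices are the cells and edges of $\Gamma_r$, two being adjacent when they meet. It is simply connected, because loops in cells normally generate the relations of $G_r$. By Lemma~\ref{lem:polygon}(b) it has no induced cycles of length $4$ or $5$, since the intersection graph of subtrees of a tree has none. The other hypotheses of the fixed point theorem are clear. So $H$ preserves some simplex, and any two invariant simplices are joined by a sequence of invariant simplices in which consecutive terms are nested.

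By (i) and (ii), the members of an invariant simplex intersect in a nonempty connected $H$-invariant graph $P$. Suppose that the simplex is not a single cell of rank $r$. Then $P$ lies in an edge, in a cell of lower rank, or in two cells of rank $r$. In each case its loops have trivial labels in $G_{r-1}$; in the last case they have winding zero by IH 2. So $P$ lifts to $\Gamma_{r-1}$. The stabilizer of a lift of $P$ in the preimage of $H$ is a lift of $H$. These lifts of $H$ form one conjugacy class under the kernel of $G_{r-1}\to G_r$, and nested simplices give the same class. Every lift of $H$ arises in this way, because it stabilizes a cell of lower rank.

Thus $H$ has a lift or stabilizes a cell of rank $r$. Part (a) follows by induction, since cells embed and their stabilizers act freely on them.

Suppose that $H$ stabilizes a cell $V$ of rank $r$. We may assume that $X_r$ is a component of the preimage of $V$. An invariant simplex properly containing $\{V\}$ gives a lift of $H$ inside $E_r$, and the first coordinate of this finite group contains no nontrivial translation. Hence, if $H$ rotates $V$, then $\{V\}$ is an isolated invariant simplex. It is then the only one, and $H$ has no lift. If $H$ does not rotate $V$, then lifting $\pi_V(H)$ to $D_\infty$ gives a lift of $H$ in $E_r$. This proves (b).

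Two lifts of $H$ in $E_r$ can differ only in the choice of a reflection of $D_\infty$, by a translation divisible by $n$. They are therefore conjugate by a power of $A^{n/2}$, whose image centralizes $H$. Following a sequence of invariant simplices proves (c).
\end{proof}

Repeated use of (c) gives the following statement.

\smallskip
\noindent$(\ast)$ \emph{If $H_1,H_2\leq G_i$ are finite and an element of $G_r$ conjugates the image of $H_1$ onto that of $H_2$, then an element of $G_i$ induces the same isomorphism $H_1\to H_2$.}

\begin{lemma}\label{lem:elementary}
Let $E\leq G_r$ be infinite and virtually cyclic, with maximal finite normal subgroup $F$. Some homomorphism from $E$ to a power of $D$ is injective on $F$.
\end{lemma}
\begin{proof}
For $r=0$ the group $F$ is trivial. Let $r\geq1$. If $F$ rotated a cell of rank $r$, the infinite group $E$ would stabilize that cell, by Lemma~\ref{lem:lift}(b). So $F$ has a lift. It suffices to find a homomorphism $E\to G_{r-1}$ which restricts to a lift on $F$. Its image will be virtually cyclic and normalize the lift, so induction or Lemma~\ref{lem:lift}(a) will apply.

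If $E=F\rtimes\mathbb Z$, use $(\ast)$. Otherwise $E=H_1*_FH_2$, with $F$ of index two in each factor. If $H_i$ has a lift, use it. If not, $H_i$ rotates a cell $V$ which $F$ does not rotate, so $\pi_V(H_i)$ is generated by $\pi_V(F)$ and the half-turn. Multiplying the elements of $H_i\setminus F$ by $\sigma$ defines a homomorphism $H_i\to\Stab(V)$ which is the identity on $F$. Its image does not rotate $V$ and so has a lift. We thus have homomorphisms $H_1,H_2\to G_{r-1}$ restricting to lifts of $F$. By Lemma~\ref{lem:lift}(c) they agree on $F$ after a conjugation.
\end{proof}

\medskip
\noindent\textbf{16. Chains of conjugates.} The \emph{birth} $\beta(H)$ of a finite group $H\leq G_r$ is the least $j$ such that $H$ is the image of a finite subgroup of $G_j$. For an element, take the group that it generates. By $(\ast)$, birth is unchanged by conjugation and by lifting, and it is monotone under inclusion. A finite subgroup of $G_i$ of birth $i\geq1$ rotates a unique cell $V$ of rank $i$, and its normalizer stabilizes $V$. Its subgroups of birth $i$ are exactly those that rotate $V$.

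In $D$, commutators and squares are rotations. So every power of $D$ satisfies the law
\begin{equation}\label{eq:law}
 g_2^{-1}g_3=g_0^{-1}g_1,\qquad\text{where } g_l=h^lgh^{-l}.
\end{equation}

\begin{lemma}\label{lem:chain}
If $g,h\in G_r$ and $\gen{g_0,\ldots,g_5}$ is finite, then \eqref{eq:law} holds.
\end{lemma}
\begin{proof}
Let $j$ be the birth of $\gen{g_0,\ldots,g_3}$. We may assume $j\geq1$. Lift this group to $G_j$, where it rotates a cell $V$, keeping the names of the elements. By $(\ast)$, some $\tilde h\in G_j$ conjugates $g_0,g_1,g_2$ to $g_1,g_2,g_3$. If $\gen{g_0,g_1,g_2}$ rotates $V$, then $\gen{g_1,g_2,g_3}$ rotates $\tilde hV$ and stabilizes $V$. So $\tilde h\in\Stab(V)$, and \eqref{eq:law} follows. Otherwise neither of these two groups rotates $V$, and therefore
\begin{equation}\label{eq:pattern}
 \pi_V(g_0),\ \pi_V(g_3)\ \text{are distinct reflections},\qquad \pi_V(g_1)=\pi_V(g_2)=1.
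\end{equation}
By $(\ast)$, the same pattern occurs in every lift to $G_j$ of a conjugate of $(g_0,\ldots,g_3)$. We show that this is impossible.

\textit{The normal closure.} Let $N$ be the normal closure of $M=\gen{g_1,\ldots,g_4}$ in $\gen{g_0,\ldots,g_5}$. We claim that $\beta(N)=j$. Suppose that $\beta(N)=i>j$. Lift $N$ to $G_i$, where it rotates a cell $W$, and put $\pi=\pi_W$. By $(\ast)$, the actions of $g_0,g_5$ on $N$ are induced by elements $x_0,x_5\in G_i$, and these stabilize $W$. The group $\pi(M)$ is trivial or generated by a reflection.

The elements $[g_0,g_l]$ for $1\leq l\leq3$ and $[g_5,g_l]$ for $2\leq l\leq4$ lie in $N$ and have birth at most $j$. Their images under $\pi$ are commutators in $D$, hence rotations, hence trivial. The elements $[g_0,g_4]$ and $[g_1,g_5]$ of $N$ are conjugate, so their images are both trivial or both nontrivial. If they were nontrivial, $\pi(g_1)$ and $\pi(g_4)$ would be the same reflection. That reflection commutes with $\pi(x_0)$, by the case $l=1$, which is a contradiction. So $\pi(x_0)$ and $\pi(x_5)$ centralize $\pi(M)$. Then $\pi(N)=\pi(M)$, and $N$ does not rotate $W$. This proves the claim.

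\textit{Two overlapping copies.} For $i=r,r-1,\ldots,j$ we find tuples $a=(a_0,\ldots,a_3)$ and $b=(b_1,\ldots,b_4)$ in $G_i$ with these properties:
\begin{itemize}
\item the image of each tuple in $G_r$ is conjugate to $(g_0,\ldots,g_3)$, and $a_1=b_1$;
\item the group $H=\gen{a,b}$ is finite, and $\beta([H,H])\leq j$.
\end{itemize}
For $i=r$ take $a_l=g_l$ and $b_l=g_l$; then $[H,H]\leq N$. Let $i>j$. If $H$ has a lift, lift both tuples. Otherwise $H$ rotates a cell $W$ of rank $i$, while $\gen a$, $\gen b$ and $[H,H]$ do not. So $\pi_W\gen a$ and $\pi_W\gen b$ are generated by distinct commuting reflections. These differ by the half-turn, and $\pi_W(a_1)=1$.

In $\Stab(W)\leq D\times D^k$ put
\[
 v=A^{n/8},\qquad u=v\,a_1va_1^{-1}.
\]
Since $16\mid n$, the element $v$ is a square, so all its coordinates are rotations of order dividing $8$. A coordinate of $u$ is trivial where $a_1$ is a reflection, and equals that of $v^2$ elsewhere. Hence $u$ commutes with $a_1$, all commutators $[u,x]$ are central, and $\pi_W(u)$ is a quarter-turn. Replace $a$ by $uau^{-1}$. This keeps $a_1$ and multiplies the other entries by central elements, so it keeps $[H,H]$. The two reflections now coincide, and the new group $H$ has a lift.

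At $i=j$, both $\gen a$ and $\gen b$ rotate the unique cell of rank $j$ rotated by $H$. By \eqref{eq:pattern}, the element $a_1$ maps to $1$ and $b_1$ maps to a reflection. This contradicts $a_1=b_1$.
\end{proof}

\section{The next relator}

Write $A=A_{r+1}$, $L=L_{r+1}$ and $\ell=\ell_{r+1}$, and let $d$ be the metric of $\Gamma_r$. By the choice of $A$, subpaths of $\ell$ of length at most $L$ are geodesic.

\medskip
\noindent\textbf{45. Paths parallel to the line.} Let a subpath $p$ of $\ell$ lie in a cell $U$. The part of $p$ after its first $L$ edges lies in $U\cap AU$, and $AU\neq U$ because $A$ has infinite order. By IH 2 and 4,
\begin{equation}\label{eq:line}
 w(p)\leq\min\bigl(n/2+34,\ 1.25L/|U|+33\bigr).
\end{equation}
Thus $\ell$ is semiclosed, and so embedded. By IH 3, $U\cap AU$ has diameter at most $28|U|$. If $28|U|<L$, it follows that $U\cap\ell$ has length at most $L+28|U|$.

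Put $\tau=n-s-t-c\geq619$. A \emph{marker} is a cell in which some subpath of $\ell$ has winding at least $\tau$. If there are no markers, put $\delta=0$. Otherwise choose a marker $V$ of greatest rank, and put $\mu=|V|$, $I=V\cap\ell$ and $\delta=45\mu$. By \eqref{eq:line} and IH 4,
\[
 L\geq468\mu,\qquad \delta\leq0.1L,\qquad 478\mu\leq|I|\leq L+28\mu<1.06L.
\]
In particular the ends of $I$ are at distance at least $440\mu>5\delta$.

\begin{lemma}\label{lem:transfer}
In Lemma~\ref{lem:polygon}\textup{(c)}, let $q$ be a subpath of $\ell$ of length at least $2L$. If there are no markers, then $q=q'$. Otherwise, whenever $A^iI=[x,y]$ lies in the interior of $q$, the cell $A^iV$ contains a subpath $[x',y']$ of $q'$ with $d(x,x')\leq\delta$ and $d(y,y')\leq\delta$. The points $x'$ occur on $q'$ in the order of the indices $i$.
\end{lemma}
\begin{proof}
Every face has winding at least $n-s-2t>t$ along $q$. By \eqref{eq:line} its scale is less than $L/28$, so its arc on $q$ is shorter than $2L$. Hence no face has rungs on both $C$ and $C'$. A face of greatest rank has winding at most $c$ along a rung shared with another face. So it has winding at least $\tau$ along $q$, and is a marker. If there are no markers, there are therefore no faces, and $q=q'$. Otherwise all faces have rank at most that of $V$. By IH 3, any cell $U\neq A^iV$ occurring as a face meets $A^iV$ in a set of diameter at most $\delta$.

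If the edge of $q$ before $x$ lies on no face, take $x'=x$. Otherwise it lies on a face $U\neq A^iV$. The arc of $U$ on $q$ ends at a vertex $z\in[x,y]$ with $d(x,z)\leq\delta$. If $z$ lies on $q'$ in the diagram, take $x'=z$. If not, let $x'\in q'$ be the other end of the rung at $z$, which $U$ shares with the next face $U'$. The arc of $U'$ on $q$ cannot pass $y$, since $d(x,y)>2\delta$. So this arc lies in $A^iV$, and as its winding exceeds $t$, we have $U'\subseteq A^iV$. Thus $x$ and $x'$ both lie in $U\cap A^iV$.

Define $y'$ symmetrically. Then $[x',y']\subseteq A^iV$ by (i). Rungs are ordered in the same way on $q$ and $q'$, which gives the last assertion.
\end{proof}

Let $\lambda=\lim d(x,A^kx)/k$, so that $d(x,A^kx)\geq k\lambda$ for all $x$. Let $o$ be the first vertex of $I$, or any vertex of $\ell$ if there are no markers. By Lemma~\ref{lem:transfer}, a geodesic from $A^{-N}o$ to $A^No$ passes within $\delta$ of the points $A^io$, $|i|\leq N-2$, in order. Letting $N\to\infty$ gives $d(o,A^ko)\leq k\lambda+2\delta$. In particular
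\[
 \lambda\geq L-2\delta\geq0.8L.
\]
Let $x,y\in\ell$ be $u$ periods apart. Comparing $y$ with the two nearest translates of $x$, and both points with translates of $o$, we obtain
\begin{equation}\label{eq:metric}
 u\lambda-2\delta\leq d(x,y)\leq u\lambda+2\delta+2L,\qquad\text{and}\qquad d(x,y)\geq L-3\delta\ \text{ if } u\geq1.
\end{equation}
Apply this to $U\cap AU\cap\ell$. We find that, for every cell $U$,
\begin{equation}\label{eq:old}
 U\cap\ell\ \text{has at most }\gamma(|U|/L)\text{ periods and diameter at most }29L.
\end{equation}
The proof of Lemma~\ref{lem:bush}(a) now applies with $\ell$ in place of a core. From here on, \emph{bush} means $(L/K_0)$-bush. A bush has diameter at most $8L$ and meets $\ell$ in at most $1.75$ periods.

\medskip
\noindent\textbf{12. Translates of the thickened line.} By \eqref{eq:line}, \eqref{eq:room} and Lemma~\ref{lem:bush}(b), the graph $Y(\ell,L/K_0)$ is closed. Let $X=X_{r+1}$ be the intersection of all closed graphs containing $\ell$, and let $E$ be its stabilizer. Then $X$ is closed and $A$-invariant, and each of its vertices lies on $\ell$ or in a bush meeting $\ell$. So $X/\gen A$ is finite, and $\gen A$ has finite index in $E$. By (i), a closed graph which meets $\ell$ arbitrarily far out in both directions contains $X$.

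\begin{lemma}\label{lem:translate}
If $gX$ contains more than $12$ periods of $\ell$, then $gX=X$.
\end{lemma}
\begin{proof}
Put $\ell'=g\ell$. The ends of the given subpath lie in graphs $C,C'$, each a vertex of $\ell'$ or a bush meeting $\ell'$. The subpath $q$ of $\ell$ between $C$ and $C'$ has more than $8.5$ periods. The graphs $C,C'$ are disjoint, as otherwise they would cover $q$. Let $q'$ be the subpath of $\ell'$ between them. Let $A'$ be the one of $gA^{\pm1}g^{-1}$ which translates $\ell'$ in the direction of $q'$, and put $z=A'^{-1}A$. We first show that $z\in E$ and that $X$ meets $\ell'$. If there are no markers, then $q=q'$ and $z=1$, so both assertions hold.

Otherwise the interior of $q$ contains seven consecutive translates of $I$, which we may take to be $A^iI$, $0\leq i\leq6$. We claim that $AV=A'V$. Write $I=[x,y]$. Lemma~\ref{lem:transfer} gives subpaths $[x',y']\subseteq V$ and $[x'',y'']\subseteq AV$ of $\ell'$, both longer than $\delta$. Identify points of $\ell'$ with their positions, so that $A'V$ contains $[x'+L,y'+L]$. If $AV\neq A'V$, this interval and $[x'',y'']$ overlap in length at most $\delta$, by IH 3. There are two cases.

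\noindent(a) $y''\leq x'+L+\delta$. Since $x''-x'\geq L-2\delta$ and $y''-x''\geq d(x,y)-2\delta$, we get $d(x,y)\leq5\delta$, which is false.

\noindent(b) $x''\geq y'+L-\delta$. Then $d(y',x'')\geq L-3\delta$, by \eqref{eq:metric} for $\ell'$. On the other hand
\[
 d(y',x'')\leq d(y,Ax)+2\delta\leq\bigl|L-|I|\bigr|+2\delta<L-3\delta.
\]

This proves the claim. The same argument applies to $A^iV$ for $0\leq i\leq5$, so $z$ stabilizes these six cells. The elements $z_i=A^{-i}zA^i$, $0\leq i\leq5$, therefore lie in the finite group $\Stab(V)$. By Lemma~\ref{lem:chain}, $z_2^{-1}z_3=z_0^{-1}z_1$. Hence $\gen{z_0,z_1,z_2}$ is normalized by $A$, and it stabilizes every $A^iV$. These cells lie in $X$, because $\tau>t$. So they lie in $z^{-1}X$, which gives $X\subseteq z^{-1}X$. As $z$ has finite order, $z\in E$. Also $V\subseteq X$ meets $\ell'$.

In both cases $A'\in E$ and $X$ meets $\ell'$, so $gX\subseteq X$. Some power of $A$ is a power of $A'$ and so preserves $gX$. Since $gX$ meets $\ell$, we also have $X\subseteq gX$.
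\end{proof}

\medskip
\noindent\textbf{2000. Completion of the induction.} We verify the hypotheses at rank $r+1$.

\textit{The stabilizer.} Let $F$ be the maximal finite normal subgroup of $E$, and let $g\in E$ fix the two ends of $X$. Since $g\ell\subseteq X$, distant points of $g\ell$ are joined to $\ell$ by bushes or lie on it. By Lemma~\ref{lem:transfer}, some vertex of $g\ell$ is within $\delta$ of $\ell$. So some $gA^j$ moves a vertex by at most $L/2+\delta<L$. By the choice of $A$ it has finite order, and hence lies in $F$. Thus $E/F$ embeds in $D_\infty$ with $A$ generating the translations. Lemma~\ref{lem:elementary} supplies the remaining coordinates of the embedding in IH 1.

\textit{The function $\theta$.} For a vertex $x\in X$, consider the closed graphs which contain $x$ and meet $\ell$. By (ii) this family is closed under finite intersections, and it contains a bush or $\{x\}$. So among the intersections of its members with $\ell$ there is a smallest interval. Let $\bar x$ be the first vertex of that interval. The map $x\mapsto\bar x$ commutes with $A$, and $d(x,\bar x)\leq8L$.

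Let $Q\subseteq X$ be closed. If $Q$ meets $\ell$, then $\bar x\in Q\cap\ell$ for all $x\in Q$. If it does not, two vertices $x,y\in Q$ lie in bushes meeting $\ell$. These bushes meet each other by (iii), and so meet on $\ell$ by (ii). Then $\bar x$ and $\bar y$ are at most $3.5$ periods apart.

For $g$ in a set of representatives of $E/\gen A$, let $\theta_g(x)$ be the position of $\overline{g^{-1}x}$ on $\ell$, in periods, with its sign reversed if $g$ interchanges the ends. Let $\theta=\theta_{r+1}$ be the average of the $\theta_g$. Elements of $E$ permute the $\theta_g$ up to a common sign and additive constants. Since $\gen{A^n}$ is normal in $E$, the element $A^n$ adds $n$ to each $\theta_g$. So $A$ adds $1$ to $\theta$. This completes IH 1, and the preceding paragraph gives IH 5.

\textit{Overlaps.} A path in $R_{r+1}$ with the label of a path in $R_i$ lifts to $X\cap U$ for a cell $U$ if $i\leq r$, and to $X\cap gX$ if $i=r+1$. By \eqref{eq:old}, $X\cap U$ contains no core path of more than $\gamma(|U|/L)\leq c$ periods. By Lemma~\ref{lem:translate}, $X\cap gX$ contains none of more than $12$ periods unless $g\in E$. So IH 5 gives the bounds $c$ and $12$ in IH 2. Using $d(x,\bar x)\leq8L$, the diameters of these intersections are at most $(29+16)L$ and $(12+16)L$. This gives IH 3.

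The alternative in IH 2 for $i\leq r$ holds because $X$ is closed. If $L\leq K|U|$, then $U$ has level zero for $Y(\ell,L/K_0)$. By \eqref{eq:line}, \eqref{eq:spread} and Lemma~\ref{lem:bush}(a), the spread of $X$ on $U$ is at most $1.25K+33+2\cdot13$. This completes IH 2.

\textit{Lengths.} The graph $X$ is convex and lies within $8L$ of $\ell$. So $R_{r+1}$ has diameter at most $(n/2+16)L\leq0.51nL$. Let a path in $X$ from $x$ to $y$ increase $\theta$ by $w\geq0$. Some $\theta_g$ increases along it by $u\geq w$. By \eqref{eq:metric},
\[
 d(x,y)\geq u\lambda-16.2L,\qquad d(x,A^{-n}y)\leq|n-u|\lambda+18.2L.
\]
The first inequality gives $w\leq1.25\,d(x,y)/L+21$. If the path is a geodesic in $R_{r+1}$, then $d(x,y)\leq d(x,A^{-n}y)$. So $u\leq n/2+17.2L/\lambda\leq n/2+22$. Finally, a path in $R_{r+1}$ joining the ends of a core path of one period has length at least $\min(L,(n-1)\lambda)=L$. This proves IH 4.

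\textit{Infinitude.} Let $G$ be the direct limit of the $G_r$, or the last of them if the sequence stops. The words $A_r$ are distinct, so only finitely many have any given length. Hence every word has finite order in some $G_r$. By Lemma~\ref{lem:lift}(a), that order divides $n$. The defining relators of $G$ are $n$th powers, so $G=B(m,n)$.

The multiplication table of a finite subgroup of $G$ holds already in some $G_r$. By Lemma~\ref{lem:lift}(a), the subgroup embeds in a power of $D$. If $B(m,n)$ were finite, it would therefore satisfy \eqref{eq:law}. But it maps onto $(\mathbb Z/2)\wr(\mathbb Z/4)$, which has two generators and exponent $8$. There \eqref{eq:law} fails for the two standard generators, since $(T^2-1)(T-1)\neq0$ in $\mathbb F_2[T]/(T^4-1)$. So $B(m,n)$ is infinite, and the Theorem is proved.\qed

\end{document}
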